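\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\CP}{{\mathbb{CP}}{}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\x}{\times}
\newcommand{\step}[1]{\medskip\noindent\underline{\smash{\textsl{#1:}}}\ \,}

\begin{document}

\title[Symplectic triple covers]{Symplectic triple covers of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented smooth $4$-manifold has a $3$-fold branched cover which is symplectic, and that the symplectic form can be chosen in the pull-back of any rational class of positive square. Degree three is optimal for the second statement. It is optimal for the first among coverings with orientable branch locus, and among all coverings if the symplectic Bogomolov--Miyaoka--Yau inequality holds.
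\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following question:

\smallskip
\noindent\textit{Is every closed oriented $4$--manifold branched covered by a symplectic one, and how many sheets does it take?}

\smallskip
\noindent The first half was raised by Auckly, Baykur, Casals, Kolay, Lidman and Zuddas \cite{ABCKLZ}, in connection with a conjecture of Eliashberg \cite[Conjecture 6.2]{Eliashberg}. They covered every simply-connected $4$--manifold by a product of surfaces, using sixteen sheets (eight in a less explicit variant). Finite fundamental groups follow, at the cost of multiplying the degree by the order of the group. They also observed that two sheets suffice for $S^1\x Y$, by Sakuma's theorem that every closed oriented $3$--manifold $Y$ has a double branched cover which fibers over the circle \cite{Sakuma}. For arbitrary fundamental groups, Fine and Panov \cite{FinePanov} construct a map of positive degree from a symplectic manifold, but their map is in general not a branched covering. We show that three sheets always suffice.

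\begin{theorem}\label{thm1}
Every closed connected oriented smooth $4$--manifold $X$ admits a $3$--fold branched covering $f\colon X'\to X$ such that $X'$ is symplectic and has a Lefschetz fibration over $S^2$. Away from finitely many points, the covering is simple and its branch locus is a smooth orientable surface.
\end{theorem}

\noindent The symplectic class can also be prescribed. The only condition is the obvious one, and $X$ need not be almost complex.

\begin{theorem}\label{thm2}
Let $X$ be as above, and let $\eta\in H^2(X;\Q)$ satisfy $\eta^2>0$. Then there are a $3$--fold branched covering $f\colon X'\to X$ and a symplectic form $\omega$ on $X'$ with $[\omega]=f^*\eta$. The branch locus is as in Theorem~\ref{thm1}.
\end{theorem}

Sakuma's theorem suggests that two sheets might be enough. In dimension four there are obstructions.

\begin{theorem}\label{thm3}
Let $X$ be as above, and let $X'\to X$ be a connected double covering branched along a smooth surface $F$, which may be empty, disconnected or non-orientable. Suppose that $X'$ carries a symplectic form $\omega$.
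\begin{enumerate}
\item[(a)] If $b^+(X)\geq2$ and $b^+(X)-b_1(X)$ is even, then $[\omega]$ is not pulled back from $X$.
\item[(b)] Suppose that $b_2(X)=0$, that $b_1(X)=k\geq3$, and that the torsion subgroup of $H_1(X;\Z)$ is nontrivial of odd order. Then $F$ is non-orientable and has at least $8(k-1)$ components. Moreover, the minimal model of $X'$ has $c_1^2\geq0$ and negative Euler characteristic.
\end{enumerate}
\end{theorem}

\noindent Part (a) applies to $\CP\cs\CP$, so the degree in Theorem~\ref{thm2} is optimal. Part (b) applies to the connected sum of three copies of $S^1\x S^3$ with the spun lens space $L(3,1)$. Hence \emph{three is the least $d$ such that every closed oriented $4$--manifold has a symplectic $d$--fold cover with orientable branch locus}. Connected branch surfaces in degree two are excluded as well. For non-orientable branch surfaces with many components we fall short of an unconditional statement. Such a cover of our example would violate the conjectural inequality $c_1^2\leq3\chi$ for minimal symplectic $4$--manifolds with $b^+>1$, and even its weak form $\chi\geq0$, usually attributed to Gompf.

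The proof of Theorem~\ref{thm1} starts from the achiral Lefschetz fibrations of Etnyre and Fuller \cite{EF}. We arrange that all the defects of such a fibration lie in disjoint balls, and take a cyclic cover of their complement, branched along a multisection. The multisection is chosen so that the preimage of each boundary sphere bounds a genuine Lefschetz fibration without $1$--handles. Any such filling is a $3$--fold cover of the ball, although not in a fiber-preserving way. This last step rests on work of Hilden, Montesinos and Edmonds \cite{Hilden,Montesinos,Edmonds}; see also \cite{BCKM} for closed manifolds and \cite{PZ} for higher degrees. Absorbing left-handed twists into boundary twists is a familiar device \cite{AO,BMV}, and our Lemma~\ref{braids} is an analogue for surface braids of the cofinality of torus links in \cite{EG}. The decomposition used for Theorem~\ref{thm2} follows Gay and Kirby \cite{GK}. Theorem~\ref{thm3} combines the theorems of Taubes with localization in Seiberg--Witten theory, a method developed in \cite{Fang,RW,Nakamura,TW,Baraglia1,Baraglia2}.

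\section{Proof of Theorem \ref{thm1}}

All manifolds and maps are smooth. Coverings preserve orientations, and symplectic forms induce the given orientation. A Lefschetz fibration has only positive critical points unless it is called \emph{achiral}.

\subsection{Preliminaries}
As in \cite{ABCKLZ}, a \emph{branched covering} is an open finite-to-one smooth surjection which is a local diffeomorphism wherever it is locally injective. A $3$--fold covering is \emph{simple} over a point of its branch locus if, near that point, it is the disjoint union of a diffeomorphism and the model $(z,x)\mapsto(z^2,x)$, with $z\in\C$. We call a $4$--manifold a \emph{link trace} if it is obtained from $B^4$ by attaching $2$--handles.

The first lemma is essentially due to Edmonds \cite{Edmonds}. We give a proof in order to control the branch locus.

\begin{lemma}\label{extend}
Let $W$ be a link trace and $p\colon\partial W\to S^3$ a simple $3$--fold covering branched along an oriented link $L$. Then $p$ extends to a $3$--fold branched covering $W\to B^4$. Away from the center of $B^4$, the extension is simple and its branch locus is a smooth oriented surface with boundary $L$.
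\end{lemma}

\begin{proof}
Turn $W$ upside down, so that it is built from $\partial W$ by adding $2$--handles and one $4$--handle. We claim that a connected simple $3$--fold covering $p\colon Y\to S^3$, branched along an oriented link $L$, extends over a $2$--handle attached along any framed knot $K\subset Y$. The extension will cover $S^3\x[0,1]$ and be branched along the trace of an oriented band move. Granting this, we arrive at a covering $p_0\colon S^3\to S^3$. We extend it over the $4$--handle by $(r,x)\mapsto(\rho(r),p_0(x))$ in polar coordinates, where $\rho$ vanishes to infinite order at $0$, has positive derivative elsewhere, and is the identity near $1$.

Put $L$ in bridge position with respect to a sphere $S$. Then $S'=p^{-1}(S)$ is a Heegaard surface for $Y$, and adding a trivial bridge stabilizes it. By the Reidemeister--Singer theorem, after adding enough bridges we may assume that $K$ is a nonseparating curve in $S'$.

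An arc in $S$ joining two branch points has as its preimage either a circle and an arc (\emph{first kind}) or a single arc (\emph{second kind}). Some arc of the first kind gives a nonseparating circle. By Hilden's theorem \cite{Hilden}, \cite[\S4]{BE}, every mapping class of $S'$ is represented by the lift of a diffeomorphism of $S$. So, after an isotopy in $S'$, the knot $K$ is the circle over an arc $a$ of the first kind. The covering extends over the trace of any band move along $a$, and the effect upstairs is to attach a $2$--handle along $K$. A half twist in the band changes the framing by one \cite{Montesinos}. Thus some band realizes the given framing.

Whether this band respects the orientation of $L$ depends only on two things: the framing of $K$ relative to $S'$, and whether $L$ crosses $S$ with the same sign at the two ends $x,y$ of $a$. Suppose the band does not respect it. Choose a branch point $x'\neq y$ whose sign is opposite to that of $x$. There is an arc of the second kind from $x$ to $x'$. Indeed, if an arc from $x$ to $x'$ is of the first kind, then by transitivity some third branch point carries a different transposition, and we pass the arc across that point. The cube of the half twist along an arc of the second kind lifts to a diffeomorphism of $S'$ supported in a disk. Applying this cube to $a$ gives an arc from $x'$ to $y$ whose circle is still isotopic to $K$ in $S'$. The band along the new arc respects the orientation.
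\end{proof}

\begin{lemma}\label{complete}
Let $B_0,\dots,B_s$ be disjoint $4$--balls in a closed $4$--manifold $X$, and let $M\to X\setminus\bigcup\Int B_j$ be a cyclic $3$--fold covering branched along a properly embedded oriented surface $F$. Suppose that the preimage of each $\partial B_j$ bounds a link trace $V_j$, and let $X'=M\cup\bigcup V_j$. Then there is a $3$--fold branched covering $f\colon X'\to X$, with branch locus as in Theorem~\ref{thm1}, which sends $V_j$ to $B_j$ and is a small perturbation of the given covering on $M$.
\end{lemma}

\begin{proof}
Let $R\subset M$ be the ramification surface and $\nu$ its normal bundle, a complex line bundle. Near $R$ the covering is the fiberwise cube $\nu\to\nu^{\otimes3}$. Choose a section $a$ of $\nu^{\otimes2}$, transverse to zero and nonvanishing on $\partial R$. Replace $w\mapsto w^3$ by $w\mapsto w^3-\rho(|w|)\,aw$, where $\rho$ is a cut-off function equal to $1$ near $0$. If $a$ is small, the new map is a branched covering ramified along the smooth surface $3w^2=a$. It has a cusp at each of the finitely many zeros of $a$. Elsewhere it is simple, and its branch locus is an embedded surface which double covers $F$ and hence is oriented. Now apply Lemma~\ref{extend} to each $V_j$.
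\end{proof}

Next we turn to mapping classes. Let $P$ be a compact connected oriented surface with boundary, and $Z\subset\Int P$ a finite set with $|Z|\geq2$. The groups $\Mod(P)$ and $\Mod(P,Z)$ consist of classes fixing $\partial P$ pointwise. We write $t_c$ for the right-handed Dehn twist about $c$, $t_{\partial P}$ for the product of the boundary twists, which is central, and $\sigma_a$ for the positive half twist along an arc $a$ joining two points of $Z$.

The kernel of $\Mod(P,Z)\to\Mod(P)$ is the braid group. A braid has a \emph{class} in $H_1(P;\Z)$, the sum of the paths of its strands. The braids of class zero are exactly the products of half twists and their inverses. This is because adding the diagonal to the configuration space kills the half twists, and $\pi_1(\mathrm{Sym}^{|Z|}P)=H_1(P;\Z)$.

A homomorphism $\kappa\colon H_1(P\setminus Z)\to\Z/3$ with value $1$ on a small positive loop around each marked point defines a cyclic branched cover $P'\to P$. If $\kappa(c)=0$, then $t_c$ lifts to the product of the twists about the three lifts of $c$. A positive half twist lifts to a product of two right-handed twists. These lifts fix $\partial P'$ pointwise and are determined by this property, so relations among such elements lift to $\Mod(P')$.

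Our local model is the following. Let $Q$ be a planar surface with boundary components $\delta_1,\dots,\delta_b$, where $b\geq2$, and let
\[
\psi=\prod_{i=1}^b t_{\delta_i}^{\epsilon_i},\qquad \epsilon_i\in\{0,1,-1\}.
\]
Mark $n\geq3b$ points in $Q$. Choose disjoint collars of the $\delta_i$, each containing three marked points, and let $\delta_i^*$ be the other boundary curve of the $i$th collar. Set
\begin{equation}\label{phi}
\varphi=\psi\,\prod_{i=1}^b\big(t_{\delta_i}t_{\delta_i^*}^{-1}\big)^{3b+2}.
\end{equation}
Then $\psi^{-1}\varphi$ is a braid whose class is a multiple of $\sum[\delta_i]=0$. We say that $n$ is \emph{admissible for $b$} if
\[
n=2+\tfrac12(3b-1)(q-2)\quad\text{for some multiple $q\geq6b$ of $3b$.}
\]
Admissible numbers are divisible by $3$ and can be arbitrarily large. The number $27$ is admissible for $b=2$.

\begin{lemma}\label{block}
Suppose that $n$ is admissible for $b$ and that $\kappa(\delta_i)=0$ for all $i$. Then the lift of $\varphi$ to $Q'$ is the monodromy of a Lefschetz fibration over the disk whose total space is a link trace. Each vanishing cycle is nonseparating or boundary parallel.
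\end{lemma}

\begin{proof}
The surface $Q'$ has $3b$ boundary components and genus $n-2$. It is therefore diffeomorphic to the Milnor fiber of $x^{3b}+y^q$. The monodromy $h$ of this singularity is a product of right-handed twists about nonseparating curves, and the corresponding Lefschetz fibration has total space $B^4$. Moreover $h^q=t_{\partial Q'}$. To see this, view the Milnor fiber as the $3b$--fold cyclic cover of a disk branched at $q$ points; then $h$ lifts the braid $\sigma_1\cdots\sigma_{q-1}$, whose $q$th power is the full twist.

Call a product of right-handed twists about nonseparating curves \emph{positive}. Put $N=3b+2\leq q$. The word $h^q$ contains some twist $t_a$ at least $q$ times. Moving $N$ of these letters to the right end, at the cost of conjugating the others, shows that $t_{\partial Q'}t_a^{-N}$ is positive. Since $t_{\partial Q'}$ is central, the same holds for \emph{every} nonseparating curve $a$.

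Let $a_1,\dots,a_{3b}$ be the lifts of the curves $\delta_i^*$. They are nonseparating, because both sides of $\delta_i^*$ contain branch points and so have connected preimage. The lift of $\varphi$ equals
\[
h^q\cdot\prod_{j=1}^{3b}\big(t_{\partial Q'}\,t_{a_j}^{-N}\big)\cdot u,
\]
where $u$ is the lift of $\prod t_{\delta_i}^{1+\epsilon_i}$, a product of right-handed boundary twists. This is a word in right-handed twists which begins with $h$. Its Lefschetz fibration is $B^4$ with one $2$--handle for each remaining letter.
\end{proof}

The last lemma will be used to close up the branch surface. Let $P_k$ be obtained from $P$ by attaching to each boundary component an external collar containing $k$ new marked points. Mapping classes of $P$ are extended by the identity. We write $x\leq y$ if $x^{-1}y$ is a product of positive half twists. This relation is invariant under multiplication on either side.

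\begin{lemma}\label{braids}
If $\beta\in\Mod(P,Z)$ is a braid of class zero, then $t_{\partial P}\,\beta\leq t_{\partial P_k}$ for all large $k$.
\end{lemma}

\begin{proof}
We first show that $\sigma_a\leq t_{\partial P}^{-1}t_{\partial P_1}$ for every arc $a\subset P$ joining two points of $Z$. The group $\Mod(P,Z)$ acts transitively on such arcs and commutes with both multitwists, so it suffices to find one.

Suppose $P$ has $m$ boundary components, and let $\Sigma$ be the closed surface of the same genus. Take a branched covering $g\colon\Sigma\to S^2$ of degree $|Z|+m$ with one simple critical point in each critical fiber. Let $D\subset S^2$ be a small disk of regular values, with center $u_\infty$ and another interior point $u_0$. An arc from $u_0$ to a critical value, which leaves $D$ once and for all, lifts to an arc $a$ joining two points of $g^{-1}(u_0)$. Choose $m$ components of $g^{-1}(D)$ not containing these two points. Let $P$ be their complement, and let $P_1$ be the complement of much smaller disks about their centers. Take $g^{-1}(u_0)$ as the set of marked points.

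As $u$ moves along a loop, $g^{-1}(u)$ describes a braid in $P_1$. A positive loop around a critical value gives a positive half twist, and one of these is $\sigma_a$. A positive loop around $u_\infty$ pushes one point around each hole, and gives $t_{\partial P}t_{\partial P_1}^{-1}$. A suitable product of all these loops is trivial. Hence $t_{\partial P}^{-1}t_{\partial P_1}$ is a product of positive half twists including $\sigma_a$, as required.

Apply this to each inclusion $P_i\subset P_{i+1}$ and multiply. We get $\sigma_{a_1}\cdots\sigma_{a_k}\leq t_{\partial P}^{-1}t_{\partial P_k}$ for any $k$ arcs in $P$. Finally, write $\beta$ as a word in half twists and their inverses. Deleting the inverses increases it, and the lemma follows.
\end{proof}

\subsection{The argument}
We construct the data of Lemma~\ref{complete} in such a way that $X'$ is a Lefschetz fibration.

\step{Step 1} By \cite[Theorem 1 and its proof]{EF}, the manifold $X$ is the union of two achiral Lefschetz fibrations over disks, which induce the same open book, with connected binding, on their common boundary. Gluing them along the pages only, we obtain
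\[
X=W\cup(S^1\x B^3).
\]
Here $W\to S^2$ is an achiral Lefschetz fibration whose fiber has one boundary component, and which restricts to the projection on $\partial W=S^1\x S^2$. We may stabilize the open book along any properly embedded arc, positively for one half of $X$ and negatively for the other. This adds a band to the fiber, together with two critical points of opposite signs. Both have as vanishing cycle the union of the arc and the core of the band.

Assume, as we may, that the fiber has positive genus. Choose disjoint arcs $a_1,\dots,a_r$ cutting it into a disk, and stabilize along all of them. Call the new fiber $P$ and the new vanishing cycles $e_1,\dots,e_r$; these curves are disjoint. Let $Q_0$ be $P$ with thin open annuli about the $e_i$ removed. It consists of the disk together with $2r$ half-bands, each straddling one copy of an $a_i$ in the boundary of the disk. Thus $Q_0$ is connected and planar, with $2r+1$ boundary components. Of these, $2r$ are curves $\delta_1,\dots,\delta_{2r}$ parallel to the $e_i$, and the last is $\partial P$. In particular $\partial P$ is still connected.

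Choose a disk $\Delta_0\subset S^2$ containing just the $2r$ new critical values, so that the vanishing cycles over it are $\delta_1,\dots,\delta_{2r}$. Over $\Delta_0$ there is a subfibration $B$ with fiber $Q_0$, outside which the fibration is a product. The $2r$ handles of $B$ cancel the $1$--handles of $Q_0\x\Delta_0$, so $B$ is a ball. The piece $S^1\x B^3$ meets $B$ in the solid torus $\partial P\x\Delta_0$, and is a collar on that solid torus. Therefore
\[
B_0=B\cup(S^1\x B^3)
\]
is a ball too.

Enclose the remaining critical values in small disks $\Delta_1,\dots,\Delta_s$. Over $\Delta_j$ let $B_j$ be the subfibration whose fiber is an annulus $Q_j$ having the vanishing cycle $c_j$ as one boundary component. This is again a ball. Let $\psi_j$ be the monodromy around $\Delta_j$. Then $\psi_j=t_{c_j}^{\pm1}$ for $j\geq1$, and $\psi_0=\prod t_{\delta_i}^{\pm1}$. With a suitable ordering, $\psi_0\psi_1\cdots\psi_s=1$ in $\Mod(P)$.

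\step{Step 2} We now choose the branch surface. Let $A$ be a collar of $\partial P$ disjoint from all the $c_j$ and $\delta_i$. Mark a set $Z\subset A$ of $n\geq\max(27,6r)$ points, with $n$ divisible by $3$. Let $\kappa$ vanish on $H_1(P\setminus A)$.

For $j\geq1$, take $Q_j$ on a side of $c_j$ from which $A$ can be reached. Keeping $c_j$ fixed, drag the other boundary curve of $Q_j$ over exactly $27$ marked points. Then $\kappa$ vanishes on both boundary curves. Define $\varphi_j$ by \eqref{phi}, with $b=2$ and $\psi=\psi_j$.

The surface $Q_0$ already contains $Z$. Define $\varphi_0$ by \eqref{phi} with $b=2r$ and $\psi=\psi_0$, using the boundary components other than $\partial P$. The braid $\psi_0^{-1}\varphi_0$ has class a multiple of $\sum[\delta_i]=-[\partial P]$, which is zero in $H_1(P)$.

The $\psi_j$ are supported away from $A$, so their product is trivial in $\Mod(P,Z)$ as well. Hence $\beta=\varphi_0\cdots\varphi_s$ is a product of conjugates of braids of class zero. Apply Lemma~\ref{braids}, choosing $k$ so that $n+k$ is admissible for $2r$. Let $Z_k$ be the enlarged marked set. We obtain a relation
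\begin{equation}\label{relation}
\varphi_0^+\,\varphi_1\cdots\varphi_s\,\sigma_1\cdots\sigma_l=1\quad\text{in }\Mod(P_k,Z_k),\qquad
\varphi_0^+=t_{\partial P_k}^{-1}\,t_{\partial P}\,\varphi_0,
\end{equation}
where the $\sigma_i$ are positive half twists. From now on we regard $P_k$ as the fiber of $W$, and include the new collar in $Q_0$.

Each of $\varphi_0^+,\varphi_1,\dots,\varphi_s$ is supported in the corresponding $Q_j$, and becomes $\psi_j$ in $\Mod(Q_j)$ when the marked points are forgotten. So \eqref{relation} is the braid monodromy of a properly embedded oriented surface $F\subset X\setminus\bigcup\Int B_j$. This surface is transverse to the fibers except at $l$ simple positive tangencies. It is a product over each $\Delta_j$, and its boundary is a closed braid in each $\partial B_j$.

Extend $\kappa$ to $P_k\setminus Z_k$. It vanishes on $\partial P$, on $\partial P_k$ and on all the curves used in \eqref{phi}. Hence \eqref{relation} lifts to the cyclic cover $P_k'$, and defines a cyclic $3$--fold covering
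\[
M\longrightarrow X\setminus\textstyle\bigcup\Int B_j
\]
branched along $F$.

\step{Step 3} For $j\geq1$, the preimage of $\partial B_j$ is the open book with page $Q_j'$ and monodromy the lift of $\varphi_j$. Let $V_j$ be the Lefschetz fibration given by Lemma~\ref{block}, and glue it to $M$ respecting the projections to $\Delta_j$.

For $j=0$, let $\widehat Q_0$ be $Q_0$ with $\partial P_k$ capped by a disk. It is planar, with $2r$ boundary components and an admissible number of marked points. Its cyclic cover $\widehat Q_0'$ is $Q_0'$ with three disks added. In $\Mod(\widehat Q_0')$, the lift of $t_{\partial P_k}$ is trivial and the lift of $t_{\partial P}$ is a product of three right-handed twists. Applying Lemma~\ref{block} to $\varphi_0$, we see that the lift of $\varphi_0^+$ is the monodromy of a Lefschetz fibration over $\Delta_0$, with fiber $\widehat Q_0'$, whose total space is a link trace.

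Attach to it three copies of $D^2\x(S^2\setminus\Int\Delta_0)$, along the products of the three capping disks with $\partial\Delta_0$. These are $2$--handles, so the result $V_0$ is again a link trace. Its boundary is the preimage of $\partial B_0$. Indeed, $\partial B_0$ is the union of the mapping torus of $Q_0$, the solid tori $\delta_i\x\Delta_0$, and the solid torus $\partial P_k\x(S^2\setminus\Int\Delta_0)$, over which the covering is trivial.

\step{Step 4} The closed manifold $X'=M\cup V_0\cup\dots\cup V_s$ maps to $S^2$. Its generic fiber is $P_k'$ with its three boundary circles capped, and has genus at least two. The critical points in the $V_j$ are of Lefschetz type. The only other critical points lie over the tangencies of $F$. There the map has the form $(x,w)\mapsto x^2-w^3$, and a small perturbation replaces each of them by two Lefschetz critical points. Thus $X'$ has a Lefschetz fibration over $S^2$, and it is symplectic by Gompf's theorem \cite[Theorem 10.2.18]{GS}. Lemma~\ref{complete} gives the branched covering $X'\to X$. \qed

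\section{Proof of Theorem \ref{thm2}}

Here we make $X'$ the union of an exact symplectic manifold and a neighborhood of the preimage of a surface dual to $\eta$.

\subsection{Preliminaries}
A \emph{weighted link} in a closed contact $3$--manifold $Y$ is a transverse link $L$ together with a class $\lambda\in H^1(Y\setminus L;\Z)$ taking the value $1$ on every positive meridian. The reduction of $\lambda$ modulo $3$ defines a cyclic branched cover $Y_L$. It carries a contact structure which depends only on the transverse isotopy class \cite{Gonzalo}. Every transverse link is transversely isotopic to a closed braid in any given supporting open book \cite{Pavelescu}. For a closed braid, the lifted open book supports the contact structure of $Y_L$; see \cite{Casey}.

We use three moves on weighted links:
\begin{enumerate}
\item[(i)] the birth of a small standard transverse unknot;
\item[(ii)] a positive band along a prescribed arc with ends on $L$;
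\item[(iii)] Legendrian surgery along a knot in $Y\setminus L$ on which $\lambda$ vanishes.
\end{enumerate}
Moves (i) and (ii) are traced by symplectic surfaces in the symplectization; compare \cite[\S2]{EG}. We spell out (ii). Approximate the arc by a Legendrian arc. Push the two strands of $L$ along it until they are the lines $\zeta=\pm\varepsilon$ in a chart $(\R\x\C,\,dz+\operatorname{Im}\bar\zeta\,d\zeta)$. The size of the chart is independent of $\varepsilon$. Let $s$ be the symplectization coordinate, and consider the surface
\[
\zeta^2=\varepsilon^2u(s,z).
\]
Here $u=1$ near the bottom and the sides, $u$ is independent of $s$ near the top, and $u$ has a single simple zero, near which it is holomorphic in $s+iz$. On this surface the symplectic form is $e^s\,ds\wedge dz$ plus $\varepsilon^2$ times a fixed form which is positive at the branch point. So the surface is symplectic for small $\varepsilon$.

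Each move gives an exact symplectic cobordism from the old cover $Y_L$ to the new one. This cobordism is a cyclic branched cover of $Y\x[0,1]$, or of the trace of the surgery. For (i) and (ii), pull back the Liouville form and add a small correction near the ramification surface, as in \cite{Gonzalo}. For (iii), the Weinstein handle lifts to three Weinstein handles. For a closed braid, adding a marked point in an external collar of the page is an instance of (i), and multiplying by a positive half twist is an instance of (ii).

\subsection{The argument}
After rescaling, we may assume that $\eta$ is integral. Put $m=\eta^2>0$.

\step{Step 1} Let $\Sigma\subset X$ be a connected surface dual to $\eta$, and build $X$ by attaching handles of positive index to a tubular neighborhood $\nu(\Sigma)$. If $\Sigma_1$ is obtained by tubing $\Sigma$ along the core of a $1$--handle, then the union of $\nu(\Sigma)$ and that handle is also the union of $\nu(\Sigma_1)$ and a $2$--handle. Trading all the $1$--handles in this way, we may assume that $C=X\setminus\Int\nu(\Sigma)$ has handles of index at most two. Doing the same with cancelling pairs, we can raise the genus $g$ of $\Sigma$ at will.

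There are spin$^c$ structures $\mathfrak s$ on $X$ with $\langle c_1(\mathfrak s),\Sigma\rangle$ arbitrarily negative, and this number is congruent to $m$ modulo $2$. So we can arrange that
\begin{equation}\label{adj}
\langle c_1(\mathfrak s),\Sigma\rangle=2-2g+m .
\end{equation}
The circle bundle $Y=\partial C$ has the open book $(P,t_{\partial P})$, where $P$ is $\Sigma$ minus $m$ disks and the binding consists of circle fibers. Let $\xi$ be the supported contact structure. The disk bundle $\nu(\Sigma)$ has a standard symplectic form with concave boundary $(Y,\xi)$, for which $\Sigma$ is symplectic and the Liouville form is defined on $\nu(\Sigma)\setminus\Sigma$; see \cite{Gay}. By \eqref{adj}, the spin$^c$ structure of $\xi$ is $\mathfrak s|_Y$. Let $\xi_j$ be supported by the open book obtained from $(P,t_{\partial P})$ by $j$ negative stabilizations along boundary parallel arcs.

\step{Step 2} By Harer's theorem, $C$ has an achiral Lefschetz fibration over the disk with bounded fiber $P_C$. As shown in \cite[\S4]{EF}, one can change the rotation number of any one of its $2$--handles by $\pm2$, by stabilizing twice and sliding the attaching circle over the two new bands. This changes the induced spin$^c$ structure by the class dual to the cocore, and these classes generate $H^2(C;\Z)$. So we may assume that the fibration induces $\mathfrak s|_C$. We may also assume that every vanishing cycle runs exactly once over some band, and hence is nonzero in $H_1(P_C)$.

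The plane field on $\partial C$ now has the same spin$^c$ structure as $\xi$, so the two differ only in their three-dimensional invariant. A negative stabilization shifts this invariant by one and makes the contact structure overtwisted. By Eliashberg's classification \cite{EliashbergOT}, after stabilizing the fibration negatively we may assume that it induces $\xi_j$ on $Y$, for some $j\geq1$.

Mark $27$ points in a collar of one boundary component of $P_C$. Treat every critical point as we treated $B_1,\dots,B_s$ in Steps 2 and 3 of the previous section. This gives a cyclic cover of the complement of some balls in $C$. Filling it in with the link traces of Lemma~\ref{block}, we obtain a Lefschetz fibration $C'$ over the disk. Each vanishing cycle of $C'$ is nonseparating, or else projects to a curve homologous to a vanishing cycle of $C$. So all of them are homologically nontrivial. Therefore $C'$ is a Stein filling of the contact structure supported by its boundary open book \cite{LP,AO,Plamenevskaya}.

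This boundary is $Y_L$ for a weighted link $(L,\lambda)$ in $(Y,\xi_j)$. Namely, $L$ is the closed braid whose monodromy is the product of the elements \eqref{phi}. To define $\lambda$, take a map from the punctured page to $S^1$ which is constant outside the collar and has degree one around each marked point. Up to homotopy relative to the boundary, this map is preserved by twists supported outside the collar and by half twists, and hence by the monodromy.

\step{Step 3} We pass from $\xi_j$ to $\xi_{j-1}$. Let $c$ be a Legendrian realization of the core of the last negative Hopf band, and let $c'$ be a Legendrian push-off. Legendrian surgery on $c\cup c'$ replaces $t_c^{-1}$ by $t_c$ in the monodromy, and so produces $(Y,\xi_{j-1})$. Smoothly, this is surgery on a $0$--framed Hopf link in a ball. Its trace is $(Y\x[0,1])\cs(S^2\x S^2)$. We must arrange that the extra summand is covered by a link trace.

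Make $L$ disjoint from $c$ and transverse to a disk $D$ spanning $c$, and keep $c'$ very close to $c$. A small standard transverse unknot can link $c$ once, with either sign. So by births we may assume that $\lambda(c)=\lambda(c')=0$ and that $L\cap D\neq\emptyset$.

Let $E\cong D^2\x[-1,1]$ be a thin neighborhood of $D$ containing $c\cup c'$. It meets $L$ in parallel strands, one through each point of $L\cap D$. Join these points by a chain of arcs in $\Int D$, and add positive bands along the arcs. In the $4$--ball $E\x[0,1]$, the branch surface is then a union of trivial disks joined in a chain by bands disjoint from their spanning disks. It is therefore a single unknotted disk, and the cyclic cover of $E\x[0,1]$ is a $4$--ball.

Now perform the two Legendrian surgeries. The union $U$ of $E\x[0,1]$ and the two handles is a punctured $S^2\x S^2$. Its preimage is a ball with six $2$--handles, which is a link trace. Replacing $U$ by a ball turns the trace of the surgeries back into $Y\x[0,1]$.

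After $j$ repetitions we reach a weighted link, still called $(L,\lambda)$, in $(Y,\xi)$.

\step{Step 4} Braid $L$ with respect to $(P,t_{\partial P})$. Its monodromy $\varphi\in\Mod(P,Z)$ maps to $t_{\partial P}\in\Mod(P)$, and we may assume $|Z|\geq2$. Represent $\lambda$ by a map to $S^1$ which is constant on the meridian disks of a neighborhood of the binding. Its restriction to the page is preserved by $\varphi$, up to homotopy relative to the boundary.

Let $\ell_i$ be the degree of this map on the $i$th boundary component. Adding a marked point in an external collar of that component raises $\ell_i$ by one. So we can make all the $\ell_i$ equal to one number $\ell$; we keep the names $P$ and $Z$. Then $t_{\partial P}$ also preserves the map, since it changes the winding number along an arc from the $i$th to the $i'$th boundary component by $\pm(\ell_i-\ell_{i'})=0$. Thus the braid $\beta=t_{\partial P}^{-1}\varphi$ preserves it too. But a braid changes the winding number along a properly embedded arc by the intersection number of the arc with the class of the braid. Hence $\beta$ has class zero.

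By Lemma~\ref{braids}, $\varphi\leq t_{\partial P_k}$ for some $k$ with $\ell+k$ divisible by $3$. So births and positive bands turn $L$ into the closed braid with monodromy $t_{\partial P_k}$. This is the union of the circle fibers over a finite set in $\Sigma$. The value of $\lambda$ on a circle fiber is $\ell+k\equiv0\pmod3$. Therefore the covering of $Y$ is pulled back from a cyclic branched covering $\Sigma'\to\Sigma$, and extends to a covering of disk bundles $\nu(\Sigma')\to\nu(\Sigma)$. The lifted open book is $(P_k',t_{\partial P_k'})$, with $3m$ binding components. So $Y_L$ is the concave boundary of the standard symplectic form on $\nu(\Sigma')$.

\step{The symplectic class} Let $X'$ be the union of $C'$, the exact cobordisms of Steps 3 and 4, and $\nu(\Sigma')$, glued along their Liouville forms. The resulting symplectic form $\omega$ is exact on $X'\setminus\Sigma'$ and positive on $\Sigma'$. So $[\omega]$ is a positive multiple of the Poincar\'e dual of $\Sigma'$.

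By construction, $X'$ is a cyclic cover of the complement of some balls in $X$, filled in with link traces. The balls are those of Step 2 and those replacing the summands $U$, and none of them meets $\Sigma$. Lemma~\ref{complete} gives a branched covering $f\colon X'\to X$. The cyclic covering is transverse to $\Sigma$ with preimage $\Sigma'$, so $f^*\eta$ is Poincar\'e dual to $\Sigma'$. Rescaling $\omega$ finishes the proof. \qed

\section{Proof of Theorem \ref{thm3}}

\subsection{Preliminaries}
Let $\iota$ be the covering involution of $X'$. The $\iota$--invariant part of $H^*(X';\R)$ is $H^*(X;\R)$. We write $\chi$ for the Euler characteristic and $\sigma$ for the signature, and put
\[
\chi_h=\tfrac14\big(\chi(X')+\sigma(X')\big)=\tfrac12\big(1-b_1(X')+b^+(X')\big).
\]
We use the following theorems about a closed symplectic $4$--manifold.
\begin{itemize}
\item If $b^+>1$, the canonical spin$^c$ structure $\mathfrak s_\omega$ has Seiberg--Witten invariant $\pm1$. Among structures with nonzero invariant, it is the only one minimizing $c_1\cdot[\omega]$ \cite{T1,T2}. In particular it depends only on $[\omega]$.
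\item A minimal manifold with $b^+>1$ has $c_1^2\geq0$ \cite{T3}.
\item A minimal manifold with $b^+=1$ and $c_1^2<0$ is ruled \cite{Liu}.
\end{itemize}

\begin{lemma}\label{local}
Suppose that $b^+(X')>1$ and $\iota^*[\omega]=\epsilon[\omega]$, where $\epsilon=\pm1$. Put $e=1-b_1(X)+b^+(X)$. If $\epsilon=1$, then $e$ is even. If $\epsilon=-1$, then $\chi_h\leq e$.
\end{lemma}

\begin{proof}
The form $\iota^*\omega$ is symplectic and cohomologous to $\epsilon\omega$. So $\iota^*\mathfrak s_\omega$ is $\mathfrak s_\omega$ if $\epsilon=1$, and its conjugate if $\epsilon=-1$. Fix an invariant metric. Pull-back by $\iota$, followed by charge conjugation when $\epsilon=-1$, is an involution $\tau$ on the space of gauge classes of irreducible configurations for $\mathfrak s_\omega$. It preserves the Seiberg--Witten equations if the perturbing self-dual form $\mu$ satisfies $\iota^*\mu=\epsilon\mu$. Since $[\omega]^2>0$, the $\epsilon$--eigenspace of $H^+(X')$ is nonzero. Hence a generic such $\mu$ admits no reducible solutions, and the moduli space $\mathcal M$ is compact.

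A fixed point of $\tau$ is a configuration fixed by a lift of $\iota$ to the spinor bundles. The lift is linear if $\epsilon=1$ and antilinear if $\epsilon=-1$. Its square is a gauge transformation fixing an irreducible configuration, so the lift is an involution. Run the usual transversality argument among the configurations fixed by each such lift. It shows that, for generic $\mu$, the fixed set $\mathcal M^\tau$ is a closed manifold. The dimension $d$ of a component is the index of the $\tau$--invariant part of the linearized equations. Let $N\in KO(\mathcal M^\tau)$ be the index bundle of the anti-invariant part.

The space $\mathcal M$ itself need not be regular. However, an equivariant finite-dimensional reduction presents it as the compact zero set of an equivariant section of a vector bundle over a manifold with involution. The Seiberg--Witten invariant is the corresponding Euler number. The localization theorem in $\Z/2$--equivariant cohomology, used as in \cite{Baraglia1,Baraglia2}, gives
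\begin{equation}\label{loc}
1\equiv SW(\mathfrak s_\omega)\equiv\big\langle w(N)^{-1},[\mathcal M^\tau]\big\rangle\pmod 2,
\end{equation}
where $w$ is the total Stiefel--Whitney class.

To compute $d$ and $N$, deform away the zeroth order terms of the linearization. It splits into the Dirac operator and the constant operator $d^*+d^+$.

If $\epsilon=1$, both eigenspaces of spinors are complex. So $d\equiv e\pmod2$, and $N$ is the sum of a complex virtual bundle and a trivial one. Then $w(N)^{-1}$ vanishes in odd degrees, and \eqref{loc} forces $e$ to be even.

If $\epsilon=-1$, the invariant spinors form a real form of the space of all spinors. They contribute the complex index of the Dirac operator, which is $\chi_h$. The invariant forms are the $(-1)$--eigenforms of $\iota^*$. Hence
\[
d=\chi_h-\big((b^+-b_1)(X')-(b^+-b_1)(X)\big)=\chi_h-(2\chi_h-e)=e-\chi_h .
\]
By \eqref{loc}, $\mathcal M^\tau$ is nonempty, so $d\geq0$.
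\end{proof}

\subsection{The argument}
In part (a) we have $b^+(X')\geq b^+(X)\geq2$, and $e$ is odd. A pulled back class is invariant, so Lemma~\ref{local} proves (a). Assume from now on the hypotheses of (b). Then $\iota^*=-1$ on $H^2(X';\R)$, and $b_1(X')\geq k\geq3$. Let $X'_0$ be a minimal model of $X'$.

\step{Step 1} Suppose that $b^+(X')=1$. Then $c_1^2(X_0')=9-4b_1-b^-<0$, so $X_0'$ is ruled and $H_1(X';\Z)$ is torsion free. But the transfer embeds the odd torsion of $H_1(X;\Z)$ in $H_1(X';\Z)$, a contradiction. Thus $b^+(X')>1$, and Lemma~\ref{local} gives $\chi_h\leq1-k$. Consequently
\begin{equation}\label{geo}
0\leq c_1^2(X_0')=8\chi_h+\sigma(X_0')\leq8(1-k)+\sigma(X'_0),
\end{equation}
and $\chi(X_0')=12\chi_h-c_1^2(X_0')<0$.

\step{Step 2} Suppose that $F$ is orientable or empty, and let $\widetilde F\subset X'$ be its preimage. The class of $\widetilde F$ is $\iota$--invariant, hence torsion. The $G$--signature theorem gives $\sigma(X')=2\sigma(X)-\widetilde F\cdot\widetilde F=0$. Since $H^2(X;\Z/2)=0$, the manifold $X$ is spin, and therefore $w_2(X')$ is dual to $\widetilde F$ \cite{Brand}. So the intersection form of $X'$ is even, and $X'=X_0'$. This contradicts \eqref{geo}.

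\step{Step 3} Let $F$ have $r$ components. Then $H_1(X\setminus F;\Z/2)$ has dimension at most $k+r$. Let $\Z^-$ be the local system on $X\setminus F$ defined by the covering. Since $H_0(X\setminus F;\Z^-)=\Z/2$, the universal coefficient theorem shows that $H_1(X\setminus F;\Z^-)$ has rank at most $k+r-1$. This rank bounds the dimension of the anti-invariant part of $H_1(X';\R)$. Hence $b_1(X')\leq2k+r-1$, and
\[
\sigma(X_0')\leq b^+(X')=2\chi_h-1+b_1(X')\leq r .
\]
By \eqref{geo}, $r\geq8(k-1)$. \qed

\section{Ancillary Remarks}

\begin{rk}[Non-orientable manifolds]
Applying Theorem~\ref{thm1} to the orientation double cover, we see that every closed non-orientable $4$--manifold has a symplectic branched cover of degree six. So the question of \cite{ABCKLZ} has a positive answer for all closed $4$--manifolds.
\end{rk}

\begin{rk}[Irregularity]
The coverings in Theorem~\ref{thm1} cannot always be chosen cyclic. A cyclic $3$--fold cover of $S^4$ is branched along an orientable surface $F$, and has $\sigma=0$ and $\chi=6-2\chi(F)\equiv2\pmod4$. It is therefore not even almost complex. In our construction the cyclic symmetry is lost in Lemma~\ref{complete}, where the link traces are mapped to balls.
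\end{rk}

\begin{rk}[Singular points]
The singular points of our branch loci are the cusps from Lemma~\ref{complete} and one cone point in each ball. We do not know whether they can be avoided in degree three. In degree two nothing is gained by allowing cone points, since the unknot is the only link whose double branched cover is $S^3$. Thus Theorems~\ref{thm1} and~\ref{thm3} concern the same class of coverings.
\end{rk}

\begin{rk}[Double covers]
It remains open which $4$--manifolds have a symplectic double branched cover. Theorem~\ref{thm3}(b) uses the vanishing of $H^2(X;\R)$ to force $\iota^*[\omega]=-[\omega]$, and part (a) concerns only invariant classes. Neither excludes a symplectic class with nonzero components in both eigenspaces. It would be interesting to know whether two sheets always suffice when $b^+(X)>0$.
\end{rk}

\end{document}
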